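\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ins}{\operatorname{Ins}}
\newcommand{\op}{\texttt{(}}
\newcommand{\cl}{\texttt{)}}

\title{Unimodular Triangulations in High Genus:\\ Entropy and Local Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We show that unimodular random triangulations have an entropy: the number of
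triangulations with $2n$ faces and genus $g\sim\theta n$ that locally resemble a
given law $\mu$ is $n^{2g}\exp(n\Sigma(\mu)+o(n))$. For triangulations of the
plane, $\Sigma(\mu)$ is computed by cutting along a spanning forest. This gives a
large deviation principle in high genus, and a variational formula for the free
energy of every model with finite range interactions.

Secondly, we show that the equilibrium laws of all such models are one-ended and
planar, with exponential degree tails. For the uniform model the only equilibrium
is Curien's hyperbolic triangulation. Finally, we prove the conjecture of Angel,
Hutchcroft, Nachmias and Ray that uniform simple triangulations of linear genus
converge locally, and we identify the limit.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A \textbf{triangulation} is obtained by gluing the sides of oriented triangles in
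pairs so as to form a connected oriented surface. It is \textbf{simple} if it has
no loops or multiple edges. Angel, Hutchcroft, Nachmias and Ray
\cite{AHNR16,AHNR18} proved that an ergodic unimodular triangulation of the plane
is hyperbolic, in any of several senses, exactly when its expected degree exceeds
six. They also showed that in this case circle packing describes the behaviour of
random walk at infinity.

The finite counterparts of these objects are triangulations whose genus is
proportional to their size. Budzinski and Louf \cite{BL21} proved the conjecture
of Benjamini and Curien that a uniform such triangulation converges locally to
the Planar Stochastic Hyperbolic Triangulation (PSHT) of \cite{Cur16,Bud18}. There
are related results for unicellular maps \cite{ACCR13}, bipartite maps
\cite{BL22} and triangulations with boundaries \cite{Lions}. These models all
have a great deal of exact structure. Once the triangles carry spins, or
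curvature is given an energy, that structure is generally lost, and even the
existence of a free energy is unclear. The usual superadditivity argument fails:
the number of triangulations is of order $n^{2g}$ up to exponential factors, so
joining two halves misses an exponential factor.

We develop a theory that applies to all such models. It starts from the question
of \emph{how many} finite triangulations resemble a given unimodular one.

The sides of the triangles are called \textbf{darts}, and each dart carries a
mark from a finite set $K$. Let $\cM$ be the space of finite or infinite marked
triangulations rooted at a dart. Two of them are close if they agree on a large
ball about the root in the dual graph. We allow vertices of infinite degree,
which makes $\cM$ compact. Write $S(M)$ for the surface $M$ with such vertices
removed, and $\rho$ for the vertex at which the root dart starts.

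Let $\cT(n,g)\subset\cM$ consist of the triangulations with $2n$ triangles and
genus $g$. For finite $M$, let $L(M)$ be the law of $M$ rooted at a uniform dart.
For a law $\mu$ on $\cM$, put
\[
  \theta(\mu)=\tfrac12-3\,\E_\mu\big[1/\deg(\rho)\big].
\]
This is continuous in $\mu$, and Euler's formula gives $\theta(L(M))=(g-1)/n$ for
$M\in\cT(n,g)$.

\begin{thm}\label{thm:entropy}
Let $\mu$ be a law on $\cM$ with $\theta=\theta(\mu)\in(0,1/2)$, and let
$g_n/n\to\theta$. For an open neighbourhood $U$ of $\mu$, let $N_n(U)$ be the
number of $M\in\cT(n,g_n)$ with $L(M)\in U$. Then
\[
  \inf_U\limsup_{n\to\infty}\frac1n\log\frac{N_n(U)}{n^{2g_n}}
  =\inf_U\liminf_{n\to\infty}\frac1n\log\frac{N_n(U)}{n^{2g_n}}.
\]
The common value $\Sigma(\mu)\in[-\infty,\infty)$ does not depend on $(g_n)$.
Moreover:
\begin{enumerate}
\item $\Sigma(\mu)=-\infty$ unless $\mu$ is unimodular and $S(M)$ is almost
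  surely a plane or an open annulus.
\item If $\mu$ is unimodular and $S(M)$ is almost surely a plane, then
  \[
    \Sigma(\mu)=F(\nu)-6\log 2,
  \]
  where $\nu$ is the skeleton of $\mu$, a random marked tree constructed in
  Section~\ref{sec:skeleton}, and $F$ is the explicit functional \eqref{eq:F}.
\end{enumerate}
\end{thm}

We call $\Sigma(\mu)$ the \textbf{entropy} of $\mu$. Since the space of laws is
compact, the theorem says that for uniform $M_n\in\cT(n,g_n)$ the empirical law
$L(M_n)$ satisfies a full large deviation principle with speed $n$. The rate
function is $\max\Sigma-\Sigma$ on $\{\theta(\mu)=\theta\}$, and is infinite
elsewhere. This is the analogue for surfaces of the theorems of Bordenave and
Caputo \cite{BC15} on sparse graphs and of Bowen \cite{Bow10a,Bow10b} on free
groups. In those settings the limits are trees. Here they contain a cycle around
every vertex of finite degree.

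\paragraph{Local models.}
A function $H:\cM\to\mathbb R$ is \textbf{local} if it depends only on a dual
ball of fixed radius about the root. Give each $M\in\cT(n,g_n)$ the weight
$\exp\sum_dH(M,d)$, where the sum is over darts. Let $Z_n$ be the total weight,
and let $M_n$ be sampled in proportion to the weights. An \textbf{equilibrium} is
a law maximising $\Sigma(\mu)+6\E_\mu[H]$ subject to $\theta(\mu)=\theta$.

\begin{thm}\label{thm:models}
Let $H$ be local and let $g_n/n\to\theta\in(0,1/2)$.
\begin{enumerate}
\item We have
  \[
    \lim_{n\to\infty}\frac1n\log\frac{Z_n}{n^{2g_n}}
    =\max_{\theta(\mu)=\theta}\big(\Sigma(\mu)+6\E_\mu[H]\big)>-\infty .
  \]
  The probability that $L(M_n)$ lies outside a given neighbourhood of the set of
  equilibria is exponentially small in $n$.
\item Every equilibrium is supported on locally finite, one-ended triangulations
  of the plane, and its root degree has an exponential tail.
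\item If $|K|=1$ and $H=0$, the only equilibrium is the PSHT $\T_\lambda$ with
  $\theta(\T_\lambda)=\theta$.
\end{enumerate}
\end{thm}

Seen from a typical vertex, an equilibrium has expected degree $6/(1-2\theta)>6$.
Thus every local model produces hyperbolic ergodic components, and these satisfy
the hypotheses of the boundary theory in \cite[\S7]{AHNR16}. Item~3 strengthens
the theorem of Budzinski and Louf to exponential concentration. In particular,
the PSHT remains the local limit after conditioning on \emph{any} rerooting
invariant event of probability $e^{-o(n)}$. We do not prove uniqueness of the
equilibrium for general $H$.

\paragraph{Simple triangulations.}
Circle packing requires a simple triangulation. It was conjectured in
\cite[\S2]{AHNR16} that the uniform simple triangulation of linear genus has a
local limit, that the expected degrees converge to a value above six, and that
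the limiting degree has a finite second moment. We confirm this. The limit is the
simple core $\T^s_\lambda$ of the PSHT. It is defined in
Section~\ref{sec:examples}, together with the generating function $B=B(\lambda)$
of triangulations of a $2$-gon and the quantity $\beta=\lambda B'/B$.

\begin{thm}\label{thm:simple}
Let $g_n/n\to\theta\in(0,1/2)$, and let $M_n$ be uniform among the $s(n,g_n)$
unmarked simple triangulations in $\cT(n,g_n)$. There is a unique $\lambda$ with
$(1+3\beta(\lambda))\,\theta(\T_\lambda)=\theta$. For every neighbourhood $U$ of
$\T^s_\lambda$, the probability that $L(M_n)\notin U$ is exponentially small in
$n$. In particular $M_n$ converges locally to $\T^s_\lambda$. Furthermore,
\[
  \lim_{n\to\infty}\frac1n\log\frac{s(n,g_n)}{n^{2g_n}}
  =(1+3\beta)\Sigma(\T_\lambda)+2\theta\log(1+3\beta)+3\beta\log\lambda-3\log B .
\]
\end{thm}

The value $\Sigma(\T_\lambda)$ is the growth rate computed explicitly in
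\cite{BL21}. The limit is locally finite, so convergence also holds in the usual
Benjamini--Schramm topology. Its degrees have exponential tails. Its expected
vertex degree is $6/(1-2\theta)$, which is the limit of the average degrees of
$M_n$. In Section~\ref{sec:extensions} we show that the circle packings converge
as well.

\paragraph{Method and earlier work.}
Cutting a triangulation along a spanning tree leaves a complex whose cycle rank
is exactly $2g$, together with a parenthesis word that records how to glue it
back. This encoding goes back to Mullin \cite{Mul67} and to Walsh and Lehman
\cite{WL72}. Reductions to trees have been used to \emph{construct} finite
approximations of planar objects \cite{Bow03,AHNR18,CGMT}. To \emph{count} the
approximations we must overcome two difficulties. A triangulation has
exponentially many spanning trees, and an error of $o(n)$ in the genus costs a
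factor $n^{o(n)}$, which may exceed the exponential term we want. For the first,
we use a forest that is a measurable function of the triangulation and of
independent bits, which exists by a theorem of Conley, Gaboriau, Marks and
Tucker-Drob \cite{CGMT}. For the second, we track the effect of each repair on
the genus exactly.

The count of trees in Lemma~\ref{lem:trees} is that of \cite{BC15,Bow10b}.
Switching two distant patterns, as we do in Section~\ref{sec:equilibria}, is a
form of the two holes argument of \cite{BL21}. For triangulations of the sphere,
exponential concentration of pattern counts was obtained by Budzinski
\cite{Bud22}.

\paragraph{Organization of the paper.}
Section~\ref{sec:examples} describes the main examples, and
Section~\ref{sec:background} collects definitions and elementary estimates.
Theorem~\ref{thm:entropy} is proved in Sections~\ref{sec:topology} and
\ref{sec:entropy}, Theorem~\ref{thm:models} in Section~\ref{sec:equilibria}, and
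Theorem~\ref{thm:simple} in Section~\ref{sec:simple}.
Section~\ref{sec:extensions} gives applications to circle packing and to surface
groups, and Section~\ref{sec:problems} lists some open problems.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{sec:examples}

\paragraph{Spins and curvature.}
Take $K=\Z/q\Z$, and let the spin of a triangle be the sum of its three marks.
Theorem~\ref{thm:models} then covers every finite range spin system on the
triangles, such as the Ising and Potts models in an external field. It also
covers weights depending on the vertex degrees truncated at any fixed level, and
weights on the number of copies of any finite pattern.

\paragraph{The PSHT.}
We use the version with loops and multiple edges. Put $\lambda_c=1/(12\sqrt3)$.

\begin{thm}[\cite{Cur16,Bud18,BL21}]\label{thm:psht}
Call a law on locally finite, one-ended, unmarked triangulations of the plane
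\textbf{$\lambda$-Markovian} if there are constants $C_p$ with the following
property. Each rooted triangulated disc with perimeter $p$ and $v$ interior
vertices appears at the root, with its vertices distinct, with probability
$C_p\lambda^v$.

For $\lambda>0$, such a law exists if and only if $\lambda\le\lambda_c$, and it
is then unique. This law $\T_\lambda$ is unimodular and ergodic. The map
$\lambda\mapsto\theta(\T_\lambda)$ is a continuous decreasing bijection from
$(0,\lambda_c]$ to $[0,1/2)$.
\end{thm}

\paragraph{Its simple core.}
A \textbf{filling} is either a single edge or a triangulated $2$-gon with two
distinct boundary vertices. Its size $|b|$ is its number of interior vertices, so
that it has $2|b|$ triangles. Let $B(\lambda)=\sum_b\lambda^{|b|}$. The
\textbf{Boltzmann law} gives $b$ the probability $\lambda^{|b|}/B(\lambda)$, and
has mean size $\beta(\lambda)$. For each $p$, the number of triangulated $p$-gons
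with $v$ interior vertices is of order $\lambda_c^{-v}v^{-5/2}$ \cite{Kri07}.
Hence $\beta$ is finite and continuous on $[0,\lambda_c]$.

We recall the core decomposition \cite{AS03}, \cite[\S7]{AHNR16}. By the estimate
just quoted and the Borel--Cantelli lemma, each triangle of $\T_\lambda$ lies in
only finitely many discs of perimeter at most two. The maximal fillings then
share no edges, and they contain all loops and multiple edges. Collapsing each of
them to an edge leaves a simple one-ended triangulation, the \textbf{core}. We
write $\T^s_\lambda$ for its law, conditioned on the root dart belonging to a
triangle of the core.

By the Markov property, changing the contents of a maximal filling from $b$ to
$b'$ multiplies probabilities by $\lambda^{|b'|-|b|}$. Thus, given the core, the
fillings are independent with the Boltzmann law. There are three edges for every
two triangles, so the root lies in the core with probability $1/(1+3\beta)$.
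Similarly, subdividing a triangle of the core into three multiplies probabilities
by $\lambda B(\lambda)^3$. It follows that $\T^s_\lambda$ has vertices of degree
three, and that it determines $\lambda$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and Definitions}\label{sec:background}

\subsection{Complexes and patterns}

A \textbf{complex} is a finite or countable set of marked triangles in which some
of the darts are glued in pairs. The remaining darts are \textbf{free}, and a
complex is \textbf{closed} if it has none. We write $\sigma d$ for the dart after
$d$ in its triangle, and $\alpha d$ for the dart glued to $d$, with $\alpha d=d$
if $d$ is free. Distances, cycles and connectivity refer to the dual graph, whose
nodes are the triangles. A simple cycle is \textbf{essential} if it does not bound
a disc in $S(M)$. The genus of a disconnected complex is the sum of the genera of
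its components.

A \textbf{pattern} is a finite, connected, rooted complex that is not closed. It
is a compact surface whose boundary circles are made of its free darts. A pattern
with $v$ interior vertices, $p$ free darts and Euler characteristic $\chi$ has
$2v+p-2\chi$ triangles. A \textbf{wheel} is a disc formed by $p\ge1$ triangles
around a single interior vertex.

An \textbf{occurrence} of a pattern $t$ in $M$ is an injection from the darts of
$t$ to those of $M$ that respects $\sigma$, the marks, and the gluings of $t$. We
allow two free darts of $t$ to be glued to each other in $M$. After its boundary
is pushed slightly inwards, $t$ is embedded in $S(M)$. We may therefore
\textbf{replace} disjoint occurrences by other patterns having the same list of
boundary lengths, and this acts on $S(M)$ by cutting and pasting.

An occurrence is \textbf{$R$-deep} if none of its boundary circles bounds, on the
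outside, a disc containing at most $R$ triangles. This is a local property. It is
\textbf{deep} if it is $R$-deep for every $R$.

\subsection{Unimodularity and families}

A law on rooted connected complexes is \textbf{unimodular} if it is unchanged
when the root is moved by $\sigma$ or by $\alpha$. This is equivalent to the mass
transport principle for darts \cite{AL07}. One consequence is that a finite
non-empty set of darts cannot be selected equivariantly in an infinite complex.
For a finite disconnected complex, $L(M)$ is the law of the component of a uniform
dart. Every $L(M)$ is unimodular, and so is every limit of such laws.

A \textbf{family} is a sequence $(\cF_n)$ of sets of complexes, each with a number
of triangles of order $n$. It \textbf{converges} to $\mu$ if $L(M_n)\to\mu$ for
every choice of $M_n\in\cF_n$. Write $\Sigma^+(\mu)$ and $\Sigma^-(\mu)$ for the
left and right sides of the identity in Theorem~\ref{thm:entropy}. By a diagonal
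argument, $\Sigma^+(\mu)$ is the largest value of
$\limsup\frac1n\log(|\cF_n|/n^{2g_n})$ over families $\cF_n\subset\cT(n,g_n)$
converging to $\mu$.

We often pass to a subfamily on which a few integer parameters of size $O(n)$ are
constant. This costs only a polynomial factor. We write $\eta(\eps)$ for any
quantity that tends to zero with $\eps$ and otherwise depends only on $\theta$
and $K$. For instance, a set of size $6n$ has at most $e^{\eta(\eps)n}$ subsets of
size at most $\eps n$.

\begin{lemma}\label{lem:simulate}
Let $\mu$ be unimodular, and let $\phi$ be a Borel function of rooted complexes
with finitely many values. Let $\mu^\phi$ be obtained from $\mu$ by giving each
dart $d$ the additional mark $\phi(M,d)$.
\begin{enumerate}
\item The members of a family converging to $\mu$ can be given additional marks
  so that the family converges to $\mu^\phi$.
\item In a family converging to $\mu^\phi$, at most $e^{o(n)}$ members differ
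  from a given one only in their additional marks.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose local functions $\phi_j$ with $\mu(\phi\ne\phi_j)\le1/j$. By
unimodularity, $\mu^{\phi_j}\to\mu^\phi$. For item~1, use the marks $\phi_j$ with
$j=j(n)$ tending to infinity slowly enough. For item~2, fix $j$. For large $n$,
the additional marks agree with $\phi_j$ at all but a fraction $2/j$ of the darts,
which leaves at most $e^{\eta(1/j)n}$ possibilities.
\end{proof}

When we use item~1, any property that holds almost surely in the limit, and that
can be verified by inspecting a finite neighbourhood of the root, holds at all
but $o(n)$ darts.

\subsection{Cutting along a spanning tree}\label{sec:cut}

Let $M$ be a triangulation with $N<\infty$ triangles and genus $g$. Choose a
rooted spanning tree of its vertices, and unglue the edges of this tree. By
Euler's formula, what remains is a connected complex with
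\begin{equation}\label{eq:gluings}
  N+2g-1
\end{equation}
gluings. Its boundary follows the contour of the tree. Mark the two darts of each
tree edge by \op{} and \cl{} in such a way that, along the boundary, the
descendants of that edge lie between them.

To \textbf{zip} a complex with such marks is to glue, repeatedly, a dart marked
\op{} to a dart marked \cl{} that immediately follows it on the boundary. Zipping
changes neither the genus nor the components of a finite complex. In the
situation above it recovers $M$.

\begin{lemma}\label{lem:rough}
There are constants $c,C>0$, depending only on $K$, such that the following hold.
There are at most $C^NN^{2g}$ rooted triangulations with $N$ triangles and genus
$g$. If $1\le g\le n/2$, then $|\cT(n,g)|\ge(cg)^{2g}$.
\end{lemma}

\begin{proof}
By \eqref{eq:gluings}, the cut complex is a plane tree of triangles with $2g$
further gluings. The tree, its marks and the set of $4g$ darts involved in these
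gluings can be chosen in exponentially many ways. Those darts can then be paired
in at most $(4g)^{2g}\le(3N)^{2g}$ ways.

For the lower bound, there are $2(6g-3)!/(12^gg!(3g-2)!)$ rooted triangulations of
genus $g$ with one vertex \cite{WL72}. Each has $4g-2$ triangles. Subdivide the
root triangle repeatedly until there are $2n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Topology of laws with finite entropy}\label{sec:topology}

If $\mu$ is not unimodular, or gives positive probability to finite
triangulations, then $N_n(U)=0$ for small $U$ and large $n$. Item~1 of
Theorem~\ref{thm:entropy} therefore reduces to the following statement.

\begin{prop}\label{prop:topology}
Let $\mu$ be a unimodular law on infinite triangulations. If $S(M)$ is neither a
plane nor an annulus with positive probability, then $\Sigma^+(\mu)=-\infty$.
\end{prop}

\begin{proof}
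Exhaust $M$ by patterns, and add to each of them the discs that its boundary
circles bound on the outside. The resulting patterns are deep. If they all have
genus zero and at most two boundary circles, then $S(M)$ is a plane or an annulus.
Hence there is a pattern $t$, of genus $\gamma$ and with $h$ boundary circles, for
which one of the following holds:
\begin{itemize}
\item[(a)] $\gamma\ge1$, and $t$ occurs with positive probability;
\item[(b)] $S(M)$ is almost surely planar, $\gamma=0$, $h\ge3$, and $t$ has a
  deep occurrence with positive probability.
\end{itemize}

Let $\cF_n\subset\cT(n,g)$ converge to $\mu$, where $g=g_n$. There is $\eps>0$
such that, for each $R$ and all large $n$, every $M\in\cF_n$ contains
$j=\lfloor\eps n\rfloor$ disjoint occurrences of $t$, which in case (b) are
$R$-deep. Replace each of them by $h$ wheels. This gives a closed complex $M'$
with $O(n)$ triangles. Let it have $c$ components and genus $g'$.

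The $jh$ boundary circles join the $j$ patterns and the $c$ components into a
connected graph. Its cycle rank is $u=jh-j-c+1\ge0$, and
\[
  g'=g-j\gamma-u .
\]
Pass to a subfamily on which $c$ is constant. The components of $M'$ can be
ordered in $c!$ ways. By Lemma~\ref{lem:rough}, there are at most
$n^{2g'}e^{O(n)}$ possible ordered lists of rooted components. To recover $M$ from
the list, it is enough to give its root and an unordered set of $j$ tuples of $h$
darts, which locate the wheels. Using $k!\ge n^ke^{-n}$ for $k=c$ and $k=j$, we
get
\[
  |\cF_n|\le\frac{n^{2g'}\,n^{jh}}{c!\,j!}\,e^{O(n)}
  \le n^{2g-2j\gamma-u}\,e^{O(n)} .
\]
This settles case (a).

In case (b), call a component of $M'$ a leaf if it contains just one of the new
wheels. Since the occurrences are $R$-deep, a leaf has either more than $R$
triangles or positive genus. There are $O(n/R)$ leaves of the first kind. There
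are $o(n)$ others, because $\mu$ is planar. Every component that is not a leaf
contains at least two new wheels, so that
\[
  u\ge j(h/2-1)-O(n/R)-o(n).
\]
Taking $R$ large gives $u\ge\eps n/4$, as required.
\end{proof}

Annuli cannot be excluded by this argument, since a long tube costs only an
exponential factor. They will be excluded for equilibria in
Section~\ref{sec:equilibria}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence of the entropy}\label{sec:entropy}

\subsection{Counting approximations of a tree}

For a dart $d$, let $T_r(d)$ describe the tree behind $d$ to depth $r$. Precisely,
$T_0(d)$ is empty, and $T_r(d)$ records the marks of $d,\sigma d,\sigma^2d$
together with, for each $d'\in\{\sigma d,\sigma^2d\}$, either the fact that $d'$
is free or the value of $T_{r-1}(\alpha d')$. The \textbf{label} $\ell_r(d)$ is
$(T_r(d),T_r(\alpha d))$ if $d$ is glued, and $(T_r(d),\text{free})$ otherwise.
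The \textbf{type} of $d$ is
$Y_r(d)=(\ell_r(d),\ell_r(\sigma d),\ell_r(\sigma^2d))$.

Let $\nu$ be a unimodular law on complexes without cycles. Let $p_\ell$ be the
probability that the root has label $\ell$, and let $\Ent(Y_r)$ be the Shannon
entropy of its type. Define
\begin{equation}\label{eq:F}
  F(\nu)=\inf_{r\ge1}F_r(\nu),\qquad
  F_r(\nu)=2\Ent(Y_r)+3\sum_{\ell\text{ glued}}p_\ell\log\frac{6p_\ell}{e}
  -2\log\frac6e .
\end{equation}

A \textbf{numbered} complex is one built on a fixed set of $2n$ triangles with
numbered sides. For a set $\cS$ of these, put $\|\cS\|=|\cS|/((2n)!\,3^{2n})$. If
$\cF\subset\cT(n,g)$ is closed under rerooting and $\cS$ is the set of its
numberings, then $|\cF|=6n\|\cS\|$.

\begin{lemma}\label{lem:trees}
Let $(\cS_n)$ be a family of numbered complexes with $2n$ triangles and $m_n$
gluings, converging to $\nu$. Then
\[
  \limsup_{n\to\infty}\frac1n\log\frac{\|\cS_n\|}{n^{m_n-2n}}\le F(\nu).
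\]
If $F(\nu)>-\infty$, there is such a family for which the limit exists and equals
$F(\nu)$.
\end{lemma}

\begin{proof}
Fix $r$. A numbered complex is determined by the type of the first dart of each
triangle, together with a matching that pairs darts labelled $(a,b)$ with darts
labelled $(b,a)$. Averaging the empirical law of these types over the three
rotations can only increase its entropy. Hence the types can be chosen in at most
$\exp(2n\Ent(Y_r)+o(n))$ ways. If $N_\ell=(6p_\ell+o(1))n$ darts have label
$\ell$, then Stirling's formula shows that the number of matchings is
\[
  e^{o(n)}\prod_{\ell\text{ glued}}(N_\ell/e)^{N_\ell/2}
  =n^{m_n}\exp\Big(3n\sum_{\ell\text{ glued}}p_\ell\log\frac{6p_\ell}e+o(n)\Big).
\]
Since $(2n)!\,3^{2n}=n^{2n}(6/e)^{2n}e^{o(n)}$, we obtain the upper bound
$F_r(\nu)$.

Conversely, assign to the triangles types from the support of $Y_r$, using each
type a number of times within $O(1)$ of its expected number. By unimodularity, we
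can match all but $O(1)$ of the darts that are meant to be glued. Leave the
others free. Induction on the depth shows that the assigned types are the true
ones, except at $O(1)$ triangles. Thus each complex arises from only polynomially
many assignments.

Every label in use has a number of darts of order $n$. A uniform matching
therefore creates $O(1)$ cycles of length at most $2r+1$ in expectation. So for at
least half of the matchings, the empirical law of the ball of radius $r-1$
converges to its law under $\nu$. These complexes have exponential rate
$F_r(\nu)\ge F(\nu)$. Now let $r$ tend to infinity slowly with $n$.
\end{proof}

\subsection{The skeleton}\label{sec:skeleton}

For the rest of this section, $\mu$ is unimodular,
$\theta=\theta(\mu)\in(0,1/2)$, and $S(M)$ is almost surely a plane or an annulus.
We use the following result.

\begin{thm}[\cite{CGMT}]\label{thm:cgmt}
A locally finite, measure preserving Borel graph on a standard probability space,
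almost all of whose components are one-ended, has outside a null set a Borel
spanning subforest all of whose components are one-ended.
\end{thm}

Fix $\eps>0$. The skeleton is constructed in three steps.

\paragraph{Adding bits.}
Give each dart an independent fair bit. Almost surely, the marked triangulation
has no non-trivial automorphism. A Borel linear order on rooted triangulations can
now be used to break any tie between darts.

\paragraph{Severing annuli.}
If $S(M)$ is a plane, we do nothing in this step. If it is an annulus, let $\ell$
be the length of its shortest essential cycles. Choose measurably a maximal set of
such cycles at mutual distances greater than $2\ell/\eps$, as is possible by
\cite{KST99}. By mass transport, the root triangle lies on a chosen cycle with
probability at most $\eps$. Disjoint essential cycles in an annulus are linearly
ordered, and mass transport rules out a first or last one. Hence the chosen cycles
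divide $M$ into finite pieces.

Each chosen cycle is an annular strip of $\ell$ triangles. The third side of each
triangle points either left or right, and both occur because the cycle is
essential. We \textbf{sever} the cycle by regluing the triangles that point left
into one wheel, and those that point right into another. This keeps the same
triangles and creates two vertices. After all chosen cycles are severed, $M$ has
become a union of finite spheres. Put a flag on one dart of each sphere.

Let $\mu'$ be the law of the component of the root, with its bits and flags. It is
unimodular, and is supported on planes and spheres without non-trivial
automorphisms. Each cycle creates two vertices and each sphere contains two of
them, so cycles and spheres have the same density. Call it $\kappa\le2\eps$ per
two triangles. Then $\theta(\mu')=\theta-\kappa$.

A closed complex $M'$ with $2n$ triangles, $c$ components and genus $g'$ has
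$\theta(L(M'))=(g'-c)/n$. The densities of its vertices and of its components are
continuous functions of $L(M')$. Hence, along any family of such complexes
converging to $\mu'$,
\begin{equation}\label{eq:densities}
  c=(\kappa+o(1))n\qquad\text{and}\qquad g'=(\theta+o(1))n .
\end{equation}

\paragraph{Cutting along a forest.}
Call a vertex a \textbf{sink} if it has infinite degree or is the start of a
flagged dart. In a component with sinks, let every other vertex choose an edge
leading one step closer, in the graph of vertices, to the set of sinks. A
component without sinks is a locally finite triangulation of the plane, and so is
one-ended. There we take the forest given by Theorem~\ref{thm:cgmt} and orient
each tree towards its end.

In both cases we obtain a measurable oriented forest in which every vertex other
than a sink has exactly one outgoing edge. Each edge has finitely many
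descendants. For edges leading into a sink of infinite degree, this follows by
sending unit mass from each vertex to the last edge of its path.

Mark the darts of each forest edge by \op{} and \cl{} as in Section~\ref{sec:cut},
and leave the other darts blank. These marks are given by a Borel function $\phi$,
defined $\mu'$-almost everywhere. The \textbf{skeleton} $\nu$ is the law obtained
from $(\mu')^\phi$ by ungluing the forest edges. It is unimodular, and it has two
further properties.

First, it has no cycles. Indeed, a cycle bounds a disc containing a finite
non-empty set of vertices of finite degree, and the forest joins this set to its
complement.

Second, zipping $\nu$ returns $(\mu')^\phi$. The two darts of a forest edge are
separated along the boundary by the finite contour of its descendants, so each
gluing is found by inspecting a finite part of the skeleton. Consequently, if a
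family converges to $\nu$, then after zipping it converges to $(\mu')^\phi$.

If $S(M)$ is almost surely a plane, then $\nu$ does not depend on $\eps$.

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
$\Sigma^+(\mu)\le F(\nu)-6\log2+\eta(\eps)$.
\end{prop}

\begin{proof}
Let $\cF_n\subset\cT(n,g)$ converge to $\mu$, where $g=g_n$. We may assume that
$\cF_n$ is closed under rerooting, and we work with its numberings. By the law of
large numbers, at least half of the $2^{6n}$ assignments of bits to each member
can be retained while the family converges to $\mu$ with independent bits.

Use Lemma~\ref{lem:simulate} to mark the chosen cycles and the flags. After we
erase $o(n)$ marks, the marked cycles are disjoint, and each has triangles
pointing both ways. Sever them. This gives a family of closed complexes $M'$
converging to $\mu'$. We may assume that the number $k$ of severed cycles and the
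number $c$ of components of $M'$ are constant on the family. Then $c\le k+1$, and
$M'$ has genus $g'=g-k+c-1$.

To recover $M$ from $M'$, we specify the $2k$ new wheels, pair them, and interleave
the triangles of each pair. The wheels contain at most $(2\eps+o(1))n$ triangles,
and a pair with $\ell$ triangles can be interleaved in at most $4^\ell$ ways. So
each $M'$ arises from at most $n^ke^{\eta(\eps)n}$ choices of $M$ with bits.

Now use Lemma~\ref{lem:simulate} to add marks approximating $\phi$. We claim that
after changing $o(n)$ of them, they describe a rooted spanning tree in each
component of $M'$. Keep a marked edge only if its descendants form a tree that is
oriented towards it and has no other marked edge leaving it. This discards $o(n)$
edges and leaves an oriented forest. In the limit, forest edges correspond to
vertices that are not sinks. Therefore, if $M'$ has $V$ vertices, the forest has
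$V-c-o(n)$ edges. Add $o(n)$ edges to obtain a spanning tree of each component,
and root it at a vertex that had no outgoing edge.

An old edge changes direction only if one of its descendants is an endpoint of a
new edge. For fixed $D$, each vertex is a descendant of at most $D$ edges that
have at most $D$ descendants. Also, the density of edges with more than $D$
descendants tends to zero as $D\to\infty$. Hence only $o(n)$ edges change
direction, which proves the claim.

Cutting along these trees gives a family converging to $\nu$, whose members
determine the complexes $M'$. By \eqref{eq:gluings}, the number $m$ of gluings
satisfies
\[
  m-2n=2g'-c=2g-2k+c-2\le2g-k .
\]
Lemma~\ref{lem:trees} now gives, for every real $F\ge F(\nu)$,
\[
  2^{6n}|\cF_n|\le n^ke^{\eta(\eps)n}\cdot n^{2g-k}e^{nF+o(n)} .\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Let $U$ be a neighbourhood of $\mu$. If $\delta>0$ is small enough, and $\eps$ is
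small enough in terms of $\delta$, then for every sequence with $g_n/n\to\theta$,
\[
  \liminf_{n\to\infty}\frac1n\log\frac{N_n(U)}{n^{2g_n}}
  \ge(1-\delta)\big(F(\nu)-6\log2\big)-\eta(\delta).
\]
\end{prop}

\begin{proof}
We may assume that $F(\nu)>-\infty$. Put $n'=\lfloor(1-\delta)n\rfloor$, and take
the family $\cS=\cS_{n'}$ given by the second part of Lemma~\ref{lem:trees}. Let
its members have $m$ gluings. Zip each $Q\in\cS$. This leaves $o(n)$ free darts,
and we close each remaining boundary circle with a wheel. We obtain a family of
closed complexes $M'$ converging to $(\mu')^\phi$.

The complexes $Q$ and $M'$ have the same number $c$ of components and the same
genus $g'$, and we may assume that both are constant on the family. By
\eqref{eq:densities}, $c\le3\eps n$ and $g'=(\theta+o(1))n'$. The cycle rank of a
complex is at least twice its genus, so that
\[
  m-2n'+c\ge2g' .
\]
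This inequality has no error term, which is what makes the construction work.

Order the components of $Q$, root each one, and forget the numbering. An
isomorphism class with $A$ automorphisms contributes at most $1/A$ to $\|\cS\|$,
and gives at least $c!/A$ different lists. Also $c!\ge n^ce^{-\eta(\eps)n}$. Hence
the number of lists is at least
\begin{equation}\label{eq:lists}
  c!\,\|\cS\|\ge n^{2g'}\exp\big(n'F(\nu)-\eta(\delta)n\big).
\end{equation}

We next correct the genus and the size. Put one more rooted triangulation, the
\textbf{buffer}, at the head of the list of components of $M'$. Form the connected
sum of all the entries in a chain, as follows. Subdivide each root triangle in a
fixed way so that it contains two disjoint triangles in its interior. Then join
consecutive entries by deleting one such triangle from each and gluing the two
holes together. This adds $O(c+1)$ triangles.

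The result $M$ lies in $\cT(n,g_n)$ provided that the buffer lies in
$\cT(n'',g'')$, where
\[
  g''=g_n-g'=(\theta\delta+o(1))n
  \qquad\text{and}\qquad n''=\delta n+O(\eps n).
\]
Since $0<\theta<1/2$ and $\eps$ is small compared with $\delta$, we have
$1\le g''\le n''/2$ for large $n$. By Lemma~\ref{lem:rough}, there are at least
$n^{2g''}e^{-\eta(\delta)n}$ choices for the buffer.

Erase the bits, flags and parentheses from $M$. It differs from $M'$ in
$O(\delta n)$ triangles, and $\mu'$ was obtained from $\mu$ by regluing a fraction
at most $\eps$ of the triangles. So $L(M)\in U$ when $\delta$ is small and $n$ is
large.

It remains to bound the number of lists and buffers that give the same $M$. We
first specify the buffer, the junctions of the chain, the marks lost there, the
added wheels and the flags. This can be done in $e^{\eta(\delta)n}$ ways. The bits
can be restored in $2^{6n'}$ ways. By item~2 of Lemma~\ref{lem:simulate}, there
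are then only $e^{o(n)}$ ways to restore the parentheses. These data determine the
list of components of $Q$. Multiplying \eqref{eq:lists} by the number of buffers
and dividing by this multiplicity proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Lemma~\ref{lem:rough} shows that $\Sigma^+$ is bounded above. By
Section~\ref{sec:topology}, we may assume that $\mu$ is as in
Section~\ref{sec:skeleton}. Combine Propositions~\ref{prop:upper} and
\ref{prop:lower}, and let $\delta\to0$. This gives
$\Sigma^-(\mu)\ge\Sigma^+(\mu)$. The two propositions may be applied to different
sequences $(g_n)$, so the value does not depend on the sequence. When $S(M)$ is
almost surely a plane, $\nu$ does not depend on $\eps$, and both bounds tend to
$F(\nu)-6\log2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equilibria}\label{sec:equilibria}

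By its definition, $\Sigma$ is upper semicontinuous on the compact set
$\{\theta(\mu)=\theta\}$. By Lemma~\ref{lem:rough}, its maximum there is finite.
Theorem~\ref{thm:entropy} and Varadhan's lemma \cite[Theorems 4.1.11 and
4.3.1]{DZ} give, for every continuous function $\Phi$ of laws,
\begin{equation}\label{eq:varadhan}
  \frac1n\log\Big(n^{-2g_n}\sum_{M\in\cT(n,g_n)}e^{n\Phi(L(M))}\Big)
  \longrightarrow\max_{\theta(\mu)=\theta}\big(\Sigma(\mu)+\Phi(\mu)\big).
\end{equation}
Under the weights $e^{n\Phi(L(M))}$, the law $L(M)$ concentrates exponentially on
the maximisers. Taking $\Phi(\mu)=6\E_\mu[H]$ proves item~1 of
Theorem~\ref{thm:models}.

\subsection{Switching}

Fix an equilibrium $\mu$. We will move triangles between two distant parts of a
finite triangulation. Let $A_1,A_2\subset\cM$ be events whose boundaries are
$\mu$-null. An \textbf{$(A_1,A_2)$-triple} is a triangulation $M$ with $2n$
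triangles and genus $g_n$, together with two darts $d_1,d_2$ such that
$(M,d_i)\in A_i$. Two triangulations \textbf{differ in at most $k$ triangles} if
they become isomorphic when at most $k$ triangles are deleted from each.

\begin{lemma}\label{lem:switch}
Suppose that for all large $n$ there is an at most $J$-to-one map from
$(A_1,A_2)$-triples to $(A_1',A_2')$-triples. Suppose that it is defined for all
but $o(n)$ choices of $d_2$, uniformly in $(M,d_1)$, and that $M$ and its image
differ in at most $k$ triangles. Then
\[
  \mu(A_1)\mu(A_2)\le JC^k\,\mu(A_1')\mu(A_2'),
\]
where $C$ depends only on $H$, and $C=1$ if $H=0$.
\end{lemma}

\begin{proof}
Choose local functions $f_1,f_2,\dots$ whose expectations determine a law. Scale
them so that $|f_i|\le1$, and so that $\sum_df_i(M,d)$ changes by at most $k$ when
$M$ changes in $k$ triangles. Put
\[
  \Delta(\zeta)=\sum_i2^{-i}\big(\E_\zeta f_i-\E_\mu f_i\big)^2,
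\]
and weight $\cT(n,g_n)$ using $\Phi(\zeta)=6\E_\zeta[H]-\Delta(\zeta)$. Then $\mu$
is the only maximiser in \eqref{eq:varadhan}, so $L(M)\to\mu$ in probability. It
follows that the normalised weight of all $(A_1,A_2)$-triples is
$6n(\mu(A_1)\mu(A_2)+o(1))$, and similarly for $(A_1',A_2')$.

Since $\Delta$ is quadratic, changing $k$ triangles changes $n\Delta(L(M))$ by
$o(1)$ as $L(M)\to\mu$. It changes $\sum_dH(M,d)$ by at most $k\log C$. Comparing
the weight of each triple with that of its image gives the result.
\end{proof}

\subsection{Equilibria are one-ended and have small degrees}

\begin{proof}[Proof of Theorem~\ref{thm:models}, item 2]
We know that $S(M)$ is almost surely a plane or an annulus. Suppose that it is an
annulus with positive probability. By mass transport it then has infinitely many
shortest essential cycles, and hence two disjoint ones. Together with the region
between them, they form a deep annular pattern with an interior vertex. So some
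such pattern $t$ has a deep occurrence at the root with probability $a>0$.

Consider two $R$-deep occurrences of $t$, far apart in a finite triangulation.
They have four boundary circles, and their complement has at most three
components. Hence two of the circles border the same component. Replace the two
annuli by a disc attached to one of these two circles and a pair of pants attached
to the other three circles. The result is connected and has the same genus. We
choose the new patterns to have the same total number of interior vertices as the
old ones, so that the number of triangles is also preserved. The pair of pants is
$R$-deep, because the two annuli were far apart.

At most two different pairs of pants are needed. By Lemma~\ref{lem:switch}, one of
them has an $R$-deep occurrence at the root with probability at least $ca^2$,
where $c>0$ does not depend on $R$. Letting $R\to\infty$, we find a deep pair of
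pants with positive probability. This is impossible in a plane or an annulus. Thus
$S(M)$ is almost surely a plane.

Since $\theta<1/2$, there are vertices of finite degree with positive probability.
In a plane, each of them is interior to a disc pattern, which we may enlarge to
have perimeter at least three. Fix such a disc $D$ that occurs at the root with
probability $a(D)>0$. Let $D^-$ be a disc with the same perimeter and one interior
vertex fewer. Replacing $D$ by $D^-$ frees two triangles for use elsewhere.

Let $q_j=\mu(\deg(\rho)>j)$ for $j\ge1$, where infinite degree is included.
Suppose that $d_1$ starts at a vertex of degree greater than $j$. Split this
vertex into two, joined by a new edge, so that one of them receives the $j$
consecutive darts beginning with $d_1$. This turns two triangles into
quadrilaterals, or one triangle into a pentagon. Add two diagonals to obtain a
triangulation. It has the same genus and two more triangles, and the new vertex
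has degree between $j+1$ and $j+5$. At the same time, replace a distant occurrence
of $D$ by $D^-$.

Take the new edge as the first dart of the image triple. Both the multiplicity of
this map and the number of triangles it changes are bounded uniformly in $j$.
Lemma~\ref{lem:switch} gives a constant $C'$ such that
\[
  a(D)\,q_j\le C'(q_j-q_{j+5})\qquad\text{for all }j\ge1.
\]
Hence $q_j$ decays exponentially. In particular $M$ is locally finite, and so it
is one-ended.
\end{proof}

\subsection{The uniform model}

\begin{proof}[Proof of Theorem~\ref{thm:models}, item 3]
For a disc pattern $t$, let $b(t)$ be the probability that it occurs at the root
with its vertices distinct. This event has $\mu$-null boundary, since all degrees
are finite. Replacing one disc by another does not affect which of the remaining
vertices coincide.

Let $t$ and $t'$ be discs with the same perimeter. If they have the same number of
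interior vertices, then exchanging them and applying Lemma~\ref{lem:switch} in
both directions gives $b(t)=b(t')$. If $t'$ has one more interior vertex, we
exchange the pair $(t,D)$ with $(t',D^-)$ and obtain
\[
  b(t)\,a(D)=b(t')\,a(D^-).
\]
Some $b(t)$ is positive, so $a(D^-)>0$. Thus $\mu$ is $\lambda$-Markovian with
$\lambda=a(D)/a(D^-)$. By Theorem~\ref{thm:psht}, $\mu=\T_\lambda$, and $\lambda$
is determined by $\theta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Simple triangulations}\label{sec:simple}

We show that filling in the edges of simple triangulations produces a fraction
$e^{-o(n)}$ of all triangulations of a suitable size. Exponential concentration
then identifies the limit.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The function $(1+3\beta(\lambda))\theta(\T_\lambda)$ is continuous. It tends to
$1/2$ as $\lambda\to0$ and vanishes at $\lambda_c$. Let $\lambda$ be any point at
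which it equals $\theta$. Its uniqueness will follow from the convergence, because
$\T^s_\lambda$ determines $\lambda$. Put $g=g_n$ and
$N=\lfloor(1+3\beta)n\rfloor$, so that $g/N\to\theta(\T_\lambda)$.

We first prove that
\begin{equation}\label{eq:corelower}
  |\cT(N,g)|\le s(n,g)\,B^{3n}\lambda^{-(N-n)}e^{o(n)} .
\end{equation}
By Theorem~\ref{thm:models}, some family containing half of $\cT(N,g)$ converges
to $\T_\lambda$. Use Lemma~\ref{lem:simulate} to mark the triangles that belong to
maximal fillings. After we erase $o(n)$ marks, the marked triangles form fillings
with no edges in common. Collapse these to edges. The result has genus $g$ and
$2n+o(n)$ triangles, and it converges to $\T^s_\lambda$. The number of ways to
fill $E$ edges with total size $v$ is at most $B^E\lambda^{-v}$. So each result
arises at most $B^{3n}\lambda^{-(N-n)}e^{o(n)}$ times.

Since $\T^s_\lambda$ is simple and locally finite, only $o(n)$ of the remaining
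edges are loops or are parallel to another edge. Subdivide each of them into
three. In every face that is no longer a triangle, insert a ring of new vertices,
one for each side. Join each of these to the two ends of its side, to its
neighbours in the ring, and to a new central vertex. We now have a simple
triangulation with $2n+o(n)$ triangles. Vertices of degree three have positive
density in it, so we can insert or delete $o(n)$ of them to reach exactly $2n$
triangles. All these repairs can be undone in $e^{o(n)}$ ways. This proves
\eqref{eq:corelower}.

Now consider any family of simple triangulations in $\cT(n,g)$ that, along a
subsequence, has at least $s(n,g)e^{-o(n)}$ members and converges to a law
$\zeta$. Insert independent Boltzmann fillings into the $3n$ edges of each member.
Let $\Ins(\zeta)$ be the law obtained by doing the same to $\zeta$ and rerooting
at a typical dart. By the law of large numbers, with probability tending to one,
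the fillings have total size $N-n+o(n)$ and the result is close to $\Ins(\zeta)$.
Each such outcome has probability $B^{-3n}\lambda^{N-n}e^{o(n)}$. Each member of
the family therefore has at least $B^{3n}\lambda^{-(N-n)}e^{-o(n)}$ such outcomes.

This insertion is injective. Indeed, the original triangulation is simple, so
every cycle of one or two edges in the result lies within a single filling and
bounds a disc there. Its other side has positive genus. The original vertices are
thus exactly those not interior to a disc of perimeter at most two. The original
triangles are those with three distinct original vertices.

By \eqref{eq:corelower} and the pigeonhole principle, for some $N'=N+o(n)$ we
obtain at least $|\cT(N,g)|e^{-o(n)}$ members of $\cT(N',g)$, forming a family
that converges to $\Ins(\zeta)$. Theorem~\ref{thm:entropy} then shows that
$\Ins(\zeta)$ has maximal entropy among laws with its value of $\theta$. By
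item~3 of Theorem~\ref{thm:models}, $\Ins(\zeta)=\T_\lambda$. In particular,
$\zeta$ is supported on locally finite triangulations of the plane, and these are
simple because they are limits of simple ones. Taking cores gives
$\zeta=\T^s_\lambda$.

If the probability of $\{L(M_n)\notin U\}$ were not exponentially small for some
open $U\ni\T^s_\lambda$, compactness would give a family as above with
$\zeta\notin U$. This contradiction proves the concentration. Finally,
\eqref{eq:varadhan} gives $|\cT(N',g)|=|\cT(N,g)|e^{o(n)}$, so the injection also
proves the reverse of \eqref{eq:corelower}. Substituting
$|\cT(N,g)|=N^{2g}\exp(N\Sigma(\T_\lambda)+o(n))$ gives the enumeration formula.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extensions}\label{sec:extensions}

\paragraph{Circle packing.}
A simple triangulation of genus at least two has a unique circle packing on a
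closed hyperbolic surface \cite{St05}. The law $\T^s_\lambda$ is ergodic and has
expected vertex degree greater than six. By \cite[Theorem 1.1]{AHNR16}, it can be
packed in the hyperbolic plane. Write $r_h$ for the radii of this packing.

\begin{corollary}
In Theorem~\ref{thm:simple}, the triangulation $M_n$ and the hyperbolic radii of
its circle packing converge jointly to $(\T^s_\lambda,r_h)$.
\end{corollary}

\begin{proof}
Let $r'$, with values in $[0,\infty]$, be a subsequential joint limit of the
radii. Every triangulated disc in $M_n$ lifts to a packing in the hyperbolic
plane. By the discrete Schwarz lemma, its radii are at most those of the maximal
packing of that disc. Along an exhaustion of the limit, the maximal radii decrease
to $r_h$ \cite{St05}. Hence $r'\le r_h$.

By Gauss--Bonnet, the mean area of a triangle of $M_n$ is $2\pi(g_n-1)/n$, which
tends to $2\pi\theta$. For the radii $r_h$, mass transport of angles shows that
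the mean area is $\pi-6\pi\E[1/\deg(\rho)]$, which is also $2\pi\theta$. The area
of a triangle is a bounded continuous function of its three radii. It is strictly
increasing in each while all are positive, and it vanishes otherwise. So $r'=r_h$
almost surely.
\end{proof}

\paragraph{Surface groups.}
The entropy also gives an analogue for surface groups of Bowen's $f$-invariant for
free groups \cite{Bow10a}. Let $M_0$ be a one-vertex triangulation of genus
$\gamma\ge2$ whose darts have distinct marks, and let $\Gamma$ be its fundamental
group. Let $\mu_0$ be the law of its universal cover, rooted above a uniform dart.
Then $\theta(\mu_0)=(\gamma-1)/(2\gamma-1)$. A shift-invariant measure $\xi$ on
$A^\Gamma$, with $A$ finite, puts further marks on the lifts of one fixed dart.
Call the resulting law $\mu_\xi$.

\begin{corollary}
The entropy $\Sigma(\mu_0)$ is finite. The quantity
$f(\xi)=(2\gamma-1)(\Sigma(\mu_\xi)-\Sigma(\mu_0))$ is invariant under measure
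conjugacy, and $f(\pi^\Gamma)=\Ent(\pi)$ for every probability measure $\pi$ on
$A$.
\end{corollary}

\begin{proof}
A cover of $M_0$ of degree $d$ has $n=(2\gamma-1)d$ and $g=(\gamma-1)d+1$. For
large $d$ there are at least $(d!)^{2\gamma-2}=n^{2g}e^{-O(n)}$ connected rooted
covers \cite{MP02}. So some law on infinite covers has finite entropy. An annular
cover has only finitely many shortest essential cycles, which mass transport
forbids. By Theorem~\ref{thm:entropy}, this law is therefore $\mu_0$.

Lemma~\ref{lem:simulate} shows that $\Sigma(\mu^\phi)=\Sigma(\mu)$ for every
$\mu$ and $\phi$. Conjugate shifts admit a joint marking in which each is a Borel
function of the other, so they have the same entropy. For $\xi=\pi^\Gamma$, each
approximation of $\mu_0$ has $\exp(n\Ent(\pi)/(2\gamma-1)+o(n))$ markings with the
correct frequencies, and most of them approximate $\mu_\xi$.
\end{proof}

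%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Open Problems}\label{sec:problems}

\begin{problem}[Phase transitions]
Is the equilibrium unique when $H$ has fixed range and is small enough? What is
the phase diagram of the Ising model, as a function of the temperature and of
$\theta$?
\end{problem}

\begin{problem}[Coexistence]
For which $H$ is almost every ergodic component of an equilibrium hyperbolic? Can
a parabolic phase occupy a positive fraction of the surface?
\end{problem}

\begin{problem}[Hard constraints]
Loops and multiple edges can be repaired locally, and Section~\ref{sec:simple}
relies on this. Does the analogue of Theorem~\ref{thm:entropy} hold for
triangulations of minimum degree seven, or for exact covers of a fixed surface?
\end{problem}

{\small
\begin{thebibliography}{99}

\bibitem{AL07}
D.~Aldous and R.~Lyons. Processes on unimodular random networks.
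\emph{Electron. J. Probab.} 12 (2007), 1454--1508.

\bibitem{ACCR13}
O.~Angel, G.~Chapuy, N.~Curien and G.~Ray. The local limit of unicellular maps in
high genus. \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{AHNR16}
O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray. Unimodular hyperbolic
triangulations: circle packing and random walk. \emph{Invent. Math.} 206 (2016),
229--268.

\bibitem{AHNR18}
O.~Angel, T.~Hutchcroft, A.~Nachmias and G.~Ray. Hyperbolic and parabolic
unimodular random maps. \emph{Geom. Funct. Anal.} 28 (2018), 879--942.

\bibitem{AS03}
O.~Angel and O.~Schramm. Uniform infinite planar triangulations.
\emph{Comm. Math. Phys.} 241 (2003).

\bibitem{BC15}
C.~Bordenave and P.~Caputo. Large deviations of empirical neighborhood
distribution in sparse random graphs. \emph{Probab. Theory Related Fields} 163
(2015).

\bibitem{Bow03}
L.~Bowen. Periodicity and circle packings of the hyperbolic plane.
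\emph{Geom. Dedicata} 102 (2003).

\bibitem{Bow10a}
L.~Bowen. A measure-conjugacy invariant for free group actions.
\emph{Ann. of Math.} 171 (2010).

\bibitem{Bow10b}
L.~Bowen. The ergodic theory of free group actions: entropy and the
$f$-invariant. \emph{Groups Geom. Dyn.} 4 (2010).

\bibitem{Bud18}
T.~Budzinski. The hyperbolic Brownian plane.
\emph{Probab. Theory Related Fields} 171 (2018).

\bibitem{Bud22}
T.~Budzinski. Multi-ended Markovian triangulations and robust convergence to the
UIPT. \emph{Ann. H. Lebesgue} 5 (2022).

\bibitem{BL21}
T.~Budzinski and B.~Louf. Local limits of uniform triangulations in high genus.
\emph{Invent. Math.} 223 (2021).

\bibitem{BL22}
T.~Budzinski and B.~Louf. Local limits of high genus bipartite maps with
prescribed degrees. \emph{Ann. Probab.} 50 (2022).

\bibitem{CGMT}
C.~Conley, D.~Gaboriau, A.~Marks and R.~Tucker-Drob. One-ended spanning
subforests and treeability of groups. arXiv:2104.07431.

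\bibitem{Cur16}
N.~Curien. Planar stochastic hyperbolic triangulations.
\emph{Probab. Theory Related Fields} 165 (2016).

\bibitem{DZ}
A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}.
Second edition, Springer, 1998.

\bibitem{KST99}
A.~Kechris, S.~Solecki and S.~Todorcevic. Borel chromatic numbers.
\emph{Adv. Math.} 141 (1999).

\bibitem{Kri07}
M.~Krikun. Explicit enumeration of triangulations with multiple boundaries.
\emph{Electron. J. Combin.} 14 (2007).

\bibitem{Lions}
T.~Lions. Local limits of uniform triangulations with boundaries in high genus.
arXiv:2603.05491.

\bibitem{MP02}
T.~M\"uller and J.-C.~Puchta. Character theory of symmetric groups and subgroup
growth of surface groups. \emph{J. London Math. Soc.} 66 (2002).

\bibitem{Mul67}
R.~Mullin. On the enumeration of tree-rooted maps. \emph{Canad. J. Math.} 19
(1967).

\bibitem{St05}
K.~Stephenson. \emph{Introduction to Circle Packing}. Cambridge University Press,
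2005.

\bibitem{WL72}
T.~Walsh and A.~Lehman. Counting rooted maps by genus, I and II.
\emph{J. Combin. Theory Ser. B} 13 (1972).

\end{thebibliography}
}

\end{document}
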